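\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Thick orbits of thin monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Zariski dense subgroup of $\Sp(2n,\ZZ)$, $n\geq 2$, which contains a transvection acts like an arithmetic group on a non-empty open cone in $\RR^{2n}$: the primitive integer vectors of the cone form finitely many orbits, and the orbit of every irrational vector is dense in the cone. For the seven thin hypergeometric groups of Brav and Thomas the cone has full measure. In particular, although the monodromy group of the mirror quintic is virtually free, finitely many of its orbits contain almost all primitive cohomology classes. The same follows for numerical classes on a quintic threefold $X$, under the spherical twist along $\mathcal O_X$ and tensoring with $\mathcal O_X(1)$.
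\end{abstract}

\maketitle

\section{Introduction}

Griffiths and Schmid (\cite{GS}) asked whether monodromy groups of families of projective varieties are arithmetic. Brav and Thomas (\cite{BT}) showed that the answer is negative even when the Zariski closure is $\Sp(4)$: seven of the fourteen hypergeometric groups attached to Calabi-Yau threefolds are virtually free, and hence `thin'. The other seven are arithmetic (\cite{SV,Singh}), and the symplectic hypergeometric groups of degrees $4$ and $6$ have by now all been sorted into the two kinds (\cite{BDN,RTTW}).

One reason to want arithmeticity is that it describes the orbits of the monodromy on cohomology. A subgroup of finite index in $\Sp(2n,\ZZ)$ has finitely many orbits on primitive integer vectors. It also moves every {\it irrational} vector, by which we mean one that is not a real multiple of an integer vector, along a dense orbit (see \cite{DR}). How much of the arithmetic of orbits survives for thin groups is a main theme of Sarnak's notes \cite{Sarnak}. The affine sieve produces almost prime points on orbits (\cite{BGS}), and for certain thin groups Bourgain and Kontorovich show that a linear form takes almost every admissible value on an orbit (\cite{BK1,BK2}). The orbits themselves are usually thought of as sparse; see the discussion of thin sets in \cite{Kont}. On the real side, the known density theorems concern vectors lying over the limit set (\cite{CG}). For the groups of Brav and Thomas the limit set is a curve, whose rational points were determined by Filip (\cite{Filip}).

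We show that both properties of arithmetic groups survive, off a closed set of measure zero. Each of the seven thin groups is generated by a transvection and a maximally unipotent matrix, whose product has eigenvalues $\exp(2\pi i a_j)$ with $(a_1,a_2,a_3,a_4)$ one of
\begin{gather*}
(\tfrac15,\tfrac25,\tfrac35,\tfrac45),\quad
(\tfrac18,\tfrac38,\tfrac58,\tfrac78),\quad
(\tfrac1{12},\tfrac5{12},\tfrac7{12},\tfrac{11}{12}),\\
(\tfrac12,\tfrac12,\tfrac12,\tfrac12),\quad
(\tfrac13,\tfrac12,\tfrac12,\tfrac23),\quad
(\tfrac14,\tfrac12,\tfrac12,\tfrac34),\quad
(\tfrac16,\tfrac12,\tfrac12,\tfrac56).
\end{gather*}
All are Zariski dense in $\Sp(4)$ (\cite{BH}). The first is the monodromy group of the mirror quintic, and is isomorphic to $\ZZ*\ZZ/5\ZZ$. By a {\it cone} we mean a set invariant under multiplication by $\RR^\times$.

\begin{theorem}\label{seven}
Let $\Gamma\subset\Sp(4,\ZZ)$ be one of these seven groups. There is a $\Gamma$-invariant open cone $\Omega\subset\RR^4$, whose complement has measure zero, such that
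\begin{itemize}
\item[(a)] the primitive integer vectors in $\Omega$ form finitely many $\Gamma$-orbits;
\item[(b)] the orbit of every irrational vector in $\Omega$ is dense in $\RR^4$.
\end{itemize}
\end{theorem}

A closed cone of measure zero contains $o(R^4)$ integer points of norm at most $R$. Thus finitely many orbits of a virtually free group contain a set of density one among the primitive vectors. Some exceptional set is needed, since the cone over the limit curve is closed and invariant. Part (b) includes a statement of Oppenheim type: the intersection numbers of any irrational class in $\Omega$ with the vanishing cycles are dense in $\RR$.

Only the size of $\Omega$ uses anything special about the seven groups. The rest is an instance of our main theorem, which applies to every Zariski dense symplectic monodromy group of degree at least $4$ with a Picard-Lefschetz transformation.

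\begin{theorem}\label{main}
Let $V_\ZZ$ be a lattice of rank $2n\geq4$ with a non-degenerate integral alternating form, and let $V=V_\ZZ\otimes\RR$. Let $\Gamma\subset\Sp(V_\ZZ)$ be Zariski dense and contain a transvection. Then there is a non-empty $\Gamma$-invariant open cone $\Omega\subset V$ such that
\begin{itemize}
\item[(a)] the primitive vectors of $V_\ZZ$ in $\Omega$ form finitely many $\Gamma$-orbits;
\item[(b)] the orbit of every irrational vector in $\Omega$ is dense in $\Omega$.
\end{itemize}
The closure of $\Omega$ is the closure of the union of the $\Gamma$-translates of the fixed hyperplane of the transvection.
\end{theorem}

No hypothesis is made on the critical exponent of $\Gamma$, which may for instance be freely generated by enormous powers of $2n$ transvections. The theorem is false for $n=1$, because a finitely generated subgroup of infinite index in ${\rm SL}(2,\ZZ)$ acts properly on a dense open subset of $\PP^1(\RR)$. We know of no earlier example of a finitely generated thin subgroup of $\Sp(2n,\ZZ)$ with an orbit of positive upper density in $\ZZ^{2n}$. Note also that the vectors whose coordinates are distinct primes, up to sign, are Zariski dense in any open cone. So each $\Gamma$ in Theorem \ref{main} has an orbit containing a Zariski dense set of vectors all of whose coordinates are prime up to sign.

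We do not determine the finitely many orbits, and we do not know whether they are distinguished by congruences.

There is a counterpart on the other side of mirror symmetry. Let $X$ be a smooth quintic threefold, with numerical Grothendieck group $\mathcal N(X)\cong\ZZ^4$.

\begin{theorem}
Outside a closed invariant cone of measure zero in $\mathcal N(X)\otimes\RR$, the primitive classes in $\mathcal N(X)$ form finitely many orbits under the group of autoequivalences generated by the spherical twist along $\mathcal O_X$ and by $\mathcal O_X(1)\otimes-$.
\end{theorem}

Indeed, the action of this group on $\mathcal N(X)\otimes\QQ$ is conjugate to the first of the seven groups (\cite{BT}, Section 1), and Theorem \ref{seven}(a) is a statement about rational lines, so it does not depend on the lattice.

In the next section we prove Theorems \ref{main} and \ref{seven} by constructing a Euclidean algorithm for $\Gamma$. A second moment estimate shows that a step without loss is available at most points. To reach {\it every} point, we run a random walk and show that it stays spread out. This uses the Furstenberg set estimate of Ren and Wang (\cite{RW}). The idea of raising the dimension of a walk by a projection theorem comes from Bourgain-Furman-Lindenstrauss-Mozes (\cite{BFLM}), and our version is closest to that of B\'enard-He (\cite{BenHe}). The difference here is that the available steps depend on the position, and at some positions there are none. The last section explains how the pieces were chosen.

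\section{A Euclidean algorithm}

For $x\in V_\ZZ$ write $T_xz=z+\ip xz x$. Every integral transvection has a power of this form. If $\ip xy$ and $\ip xz$ are non-zero, there is an integer $m$ with
\begin{equation}\label{round}
0<|\ip y{T_x^mz}|\leq|\ip xy|\,|\ip xz|.
\end{equation}
In ${\rm SL}(2,\ZZ)$ we can take $\ip xy=1$, and rounding to the nearest integer then halves the pairing. This is the usual Euclidean algorithm. In a thin group all the numbers $\ip xy$ may be large, and (\ref{round}) loses a constant factor. We first show how to gain instead, using three transvections.

Let $v=v_0,v_1,v_2\in V_\ZZ$ be linearly independent and pairwise non-orthogonal. Put $T_i=T_{v_i}$, $T=T_0$, and $G=\langle T_0,T_1,T_2\rangle$. Let $U$ be the span of the $v_i$, and let the primitive vector $r$ span the radical of $U$. Choose disjoint closed intervals $I_i$ around the three points $[v_i]$ of $\PP(U/\RR r)$. After replacing the $v_i$ by multiples, we may assume that for $m\neq0$ the map $T_i^m$ takes the complement of $I_i$ into the interior of $I_i$, and does not shorten vectors of $U/\RR r$ with direction outside $I_i$. By ping-pong, $G$ is free on the $T_i$, and an element which is not conjugate to a power of a generator is hyperbolic on $U/\RR r$. A {\it syllable} of a reduced word is a maximal power of one generator.

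The group $G$ acts on the affine plane
$$\Aff=\{a\in U^*: a(r)=1\}.$$
A vector $z\in V$ with $D=\ip rz\neq0$ determines the point $a_z=\ip\cdot z/D$ of $\Aff$. The number $D$ is $G$-invariant, and $a_{gz}=ga_z$. The {\it denominator} of a rational point $a$ is the least $q\geq 1$ such that $qa$ is integral on $U\cap V_\ZZ$. It is also $G$-invariant. We fix a Euclidean norm $|\cdot|$ on $V$, and write $\|z\|$ for the distance from $z$ to $\RR v$.

\begin{proposition}\label{plane}
There is an $S>0$ such that for every $S'>0$ and all sufficiently large $N$, there is a $q_0$ with the following property. Suppose that $0<|\ip vz|\leq N^{-S}|D|$, and that $a_z$ is not a rational point of denominator at most $q_0$. Then some $g\in G$ satisfies
$$0<|\ip v{gz}|\leq N^{-S'}|D|\qquad\textrm{and}\qquad\|gz-z\|\leq N|D|.$$
\end{proposition}

The proof occupies the next five sections. There $N$ tends to infinity, and sets and measures are allowed to depend on $N$. The constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on $G$ and on any fixed exponents, but not on $N$ or $z$.

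Put $e=v_1/\ip v{v_1}$, and use $c=a(v)$, $p=a(e)$ as coordinates on $\Aff$. Then $T(c,p)=(c,p-c)$. If $g\in G$ and $h=\ip v{g^{-1}v}\neq0$, write
$$g^{-1}v=h(e+\tau v+\sigma r),\qquad gv=-h(e+\tau'v+\sigma'r).$$
The point $(c',p')=g(c,p)$ is then determined by
\begin{equation}\label{move}
c'=h(p+\tau c+\sigma),\qquad c=-h(p'+\tau'c'+\sigma').
\end{equation}
In particular $g$ preserves area. Multiplying $g$ on either side by a power of $T$ only changes $\tau$ or $\tau'$ by an integer.

Since $G$ fixes $U^\perp$ pointwise, $(g-1)z$ depends only on $Da_z$. Since $T$ acts trivially modulo $v$, it follows that
\begin{equation}\label{drift}
\|gT^mz-z\|\lesssim|g|\,|D|\qquad\textrm{whenever $T^ma_z=O(1)$.}
\end{equation}

\section*{The letters}

We need more than $H$ elements with $|h|$ about $H$. The count below is a form of Beardon's theorem (\cite{Beardon}) that a non-elementary Fuchsian group with a cusp has critical exponent greater than $1/2$.

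\begin{lemma}\label{letters}
There are constants $0<\kappa<1$ and $\lambda\neq0$ with the following property. Let $N$ be large and $K=\lfloor N^\kappa\rfloor$. There are a number $H$ with $K^2\lesssim H\leq N^{1/10}$, and a set $\X$ of reduced words in $T_1,T_2$, each with $O(\log N)$ syllables and norm at most $N^{1/10}$, such that
\begin{itemize}
\item[(i)] $M:=|\X|/H\geq K^3$;
\item[(ii)] on $\X$ we have $H\leq|h|<2H$ and $\tau,\tau'=O(1)$;
\item[(iii)] each of $\sigma$ and $\sigma'$ is injective on $\X$;
\item[(iv)] $\X$ is the union of classes $\X_k$, $K\leq k<2K$, each of size at most $N^{o(1)}|\X|/K$, with $1/\sigma=\lambda k+O(1)$ on $\X_k$;
\item[(v)] $|\sigma'|\asymp1/K$, and $\sigma'$ has the sign of $-\lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $C\geq2$ with $|T_1^jT_2|\leq Cj$ for $j\geq1$. The harmonic series diverges, so there are $j_0$ and $0<\epsilon<1/4$ with $\sum_{j\leq j_0}(Cj)^{-1-4\epsilon}\geq1$. Let $n(Z)$ be the number of words
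$$s=T_2(T_1^{j_1}T_2)\cdots(T_1^{j_t}T_2)\qquad\textrm{with}\qquad\prod_i Cj_i\leq Z.$$
Then $n(Z)\geq\sum_{j\leq j_0}n(Z/Cj)$, so $n(Z)\gtrsim Z^{1+4\epsilon}$ by induction. Take $Z=N^{1/20}$ and $\kappa=\epsilon/20$, and consider the $n(Z)K^2$ elements
$$g=T_1^{k'}sT_1^k,\qquad K\leq k,k'<2K.$$
They have norm $O(ZK^2)$.

Write $h_i=\ip v{v_i}$ and $b=\ip{v_1}{v_2}$. The vector $s^{-1}T_1^{-k'}v$ has the form $v+n_0v_1+n_2v_2$ with $n_0,n_2\in\ZZ$. Modulo $r$ it has length $\gtrsim K$ and direction in $I_2$, so $|n_2|\gtrsim K$ and $|n_0|\lesssim|n_2|$. Hence
$$g^{-1}v=v+n_1v_1+n_2v_2,\qquad n_1=n_0+kh_1-kbn_2,$$
and $n_1/n_2=-bk+O(1)$. Write $v_2=h_2(e+\tau_2v+\sigma_2r)$, where $\sigma_2\neq0$. Then
$$h=n_1h_1+n_2h_2,\qquad h\sigma=n_2h_2\sigma_2,\qquad h\tau=1+n_2h_2\tau_2.$$
So $|h|\asymp K|n_2|\gtrsim K^2$, $\tau=O(1)$, and $1/\sigma=\lambda k+O(1)$ with $\lambda=-bh_1/(h_2\sigma_2)$. The same computation for $gv$ gives $\tau'=O(1)$ and $1/\sigma'=-\lambda k'+O(1)$.

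It remains to arrange (iii). The number $\sigma$ determines $n_1/n_2$, and by ping-pong $(n_1,n_2)$ determines $g$. Fix $s$ and $k'$. We have $\gcd(n_1,n_2)=\gcd(n_0+kh_1,n_2)$. The integer $n_2$ has $N^{o(1)}$ divisors $d$, and each divides $n_0+kh_1$ for at most $1+|h_1|K/d$ values of $k$. So the gcd is $N^{o(1)}$ for at least nine tenths of the values of $k$. The same holds for $gv$. On the elements which satisfy both conditions, $\sigma$ and $\sigma'$ are $N^{o(1)}$-to-one. We can therefore keep a proportion $N^{-o(1)}$ of our elements on which both are injective and $|h|$ lies in one range $[H,2H)$. This gives (iv), and (i) holds since $H\lesssim ZK^2$.
\end{proof}

We call the elements of $\X$ {\it letters}. The numbers $h\sigma$ have bounded denominators, so the values of $\sigma$ on $\X$ are $\gtrsim H^{-2}$ apart, and likewise for $\sigma'$. In particular $|\X|\lesssim H^2$.

\section*{Counting moves}

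Put
$$L=N/H,\qquad \rho=1/(KL),$$
so that $N^{-1}\leq\rho\leq N^{-9/10}$. For $N^{-O(1)}\leq\rho_1\leq\rho$, let $B(\rho_1)$ be the quotient by $T$ of the strip $\rho_1\leq c<2\rho_1$. We identify it with the fundamental domain $0\leq p<c$. A {\it move} from $a\in B(\rho_1)$ to $B(\rho_2)$ is a pair $(g,m)\in\X\times\ZZ$ with $\rho_2\leq c(gT^ma)<2\rho_2$. It ends at the class of $gT^ma$.

\begin{lemma}\label{variance}
Let $\mathcal Y\subset\X$, and let $J$ be an interval of length at most $K\rho_1$ whose endpoints are $O(\rho)$. For $a=(c,p)\in B(\rho_1)$ put
$$f(a)=\#\{(g,m)\in\mathcal Y\times\ZZ: c(gT^ma)\in J\},\qquad \bar f(a)=\frac{|J|}{c}\sum_{g\in\mathcal Y}\frac1{|h|}.$$
The mean of $(f-\bar f)^2$ over $B(\rho_1)$ is at most the mean of $\bar f$ plus $o(1)$. The same holds with $g^{-1}$ in place of $g$.
\end{lemma}

\begin{proof}
Use the coordinates $u=1/c$ and $t=p/c\in\RR/\ZZ$, in which area is $u^{-3}du\,dt$. Since $|J|<|h|c$, each letter occurs with at most one $m$. By (\ref{move}) it occurs exactly when $t$ lies in the arc $-\tau-\sigma u+(u/h)J$. Thus $\bar f$ is the mean of $f$ over $t$, and the diagonal terms contribute at most $\bar f$ to the variance.

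For two distinct letters, cut the range of $u$ into intervals of length $1/|\sigma-\tilde\sigma|\lesssim H^2$. On one such interval, freeze $u$ in the terms $(u/h)J$ and in the density $u^{-3}$. One arc then turns exactly once around the circle relative to the other, so their covariance has mean zero. The errors due to freezing and to the incomplete last interval are $O(H^2\rho)$. There are $O(H^4)$ pairs, and $H^6\rho=o(1)$. The statement for inverses follows from the symmetry of (\ref{move}).
\end{proof}

Call a subset of $B(\rho_1)$ {\it small} if it is a Boolean combination of $N^{O(1)}$ half-planes and has relative area at most $N^{-\eta}$, for some fixed $\eta>0$.

\begin{lemma}\label{pull}
Let $\rho_2$ be $\rho_1$ or $\rho_1/K$, and let $F\subset B(\rho_2)$ be small. Every point of $B(\rho_1)$ outside a small set has a move to $B(\rho_2)$, and the proportion of its moves which end in $F$ is uniformly $o(1)$.
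\end{lemma}

\begin{proof}
Put $M_1=M\rho_2/\rho_1\geq K^2$. By Lemma \ref{variance} and Chebyshev's inequality, there are at least $M_1/8$ moves outside a set of relative area $O(K^{-2})$. By the same lemma, the number of moves arriving at a point of $B(\rho_2)$ has root mean square $O(M\rho_1/\rho_2)$. Moves preserve area. So by Cauchy-Schwarz the mean over $B(\rho_1)$ of the number of moves ending in $F$ is $O(N^{-\eta/2}M_1)$. This number is therefore at most $N^{-\eta/4}M_1$ outside a set of relative area $O(N^{-\eta/4})$. Only $N^{O(1)}$ affine maps are involved, so the exceptional set is small.
\end{proof}

Let $B=B(\rho)$ and $M'=\max_k|\X_k|/H$, so that $M/K\leq M'\leq N^{o(1)}M/K$. Let $C_0$ be a large constant, depending only on $G$. We call $a\in B$ {\it good} if
\begin{itemize}
\item[(G1)] it has at least $M/8$ moves to $B$;
\item[(G2)] for each $k$, at most $2M'$ of these use a letter of $\X_k$;
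\item[(G3)] at most $4C_0M$ pairs $(g,m)\in\X\times\ZZ$ satisfy $|c(g^{-1}T^ma)|\leq C_0\rho$.
\end{itemize}
By Lemma \ref{variance} the other points, which we call {\it bad}, have relative area $O(K^2/M)=O(1/K)$. They form a small set.

The {\it walk} chooses one of the moves from a good point to $B$ uniformly at random, and dies if it lands on a bad point. If $\nu$ is a measure of mass at most $1$ on the good points, we write $\nu'$ for the measure on the good points obtained after one step.

\section*{The walk spreads out}

We use the following form of the Furstenberg set estimate. A $\delta$-tube is the $\delta$-neighbourhood of a line.

\begin{theorem}[Ren-Wang, \cite{RW}, Theorem 4.1]\label{RW}
Given $0<\omega\leq1$, $0<\alpha\leq2$ and $\epsilon>0$, there is an $\eta>0$ such that the following holds for small $\delta$. Let $\mathcal P$ be a non-empty set of squares of the $\delta$-grid in $[0,1]^2$, at most $\delta^{-\eta}t^\alpha|\mathcal P|$ of which meet any disc of radius $t\geq\delta$. Let $\mathcal T$ be a set of $\delta$-tubes. Suppose that each square of $\mathcal P$ meets $M_1$ tubes of $\mathcal T$ with $\delta$-separated directions, at most $\delta^{-\eta}t^\omega M_1$ of which lie in any arc of length $t\geq\delta$. Then
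$$|\mathcal T|\geq M_1\,\delta^{\epsilon-\min\{\alpha,(\alpha+\omega)/2,1\}}.$$
\end{theorem}

We will take $\delta=N^{-2}$ and $\omega=\kappa/2$. In this section distances are measured in the coordinates
$$X=c/\rho,\qquad Y=Kp.$$
Here $T(X,Y)=(X,Y-X/L)$, so $T^m$ distorts distances by a bounded factor when $m=O(L)$. Let $\mathcal B=[1,2)\times[0,1)$. It contains $\asymp L$ points of each $T$-orbit in the strip $1\leq X<2$. The {\it lift} $\tilde\nu$ of a measure $\nu$ on $B$ is the restriction to $\mathcal B$ of $L^{-1}\sum_mT^m_*\nu$.

Suppose that $g$ is a letter and that $T^{m'}gT^m$ takes a point of $\mathcal B$ to a point of $\mathcal B$. Then $m,m'=O(L)$, and (\ref{move}) for this map reads
\begin{equation}\label{scaled}
X'=hL(Y+K\sigma+\theta X),\qquad X=-hL(Y'+K\sigma'+\theta'X'),
\end{equation}
where $\theta,\theta'=O(1)$ and $N\leq|h|L<2N$.

\begin{lemma}\label{step}
Fix $s\geq1$ and an affine function $\ell$ of slope $\alpha\in(0,2]$. Suppose that $\tilde\nu$ gives mass at most $N^{-\ell(t)+o(1)}$ to discs of radius $N^{-t}$, uniformly for $|t-s|\leq1$. Fix
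$$d<\ell(s)+\min\{\alpha,\omega,2-\alpha\}.$$
After discarding mass $o(1)$ from $\nu'$, its lift gives mass $O(N^{-d})$ to discs of radius $N^{-s}$.
\end{lemma}

\begin{proof}
Cut the fundamental domain $B$ by a grid of squares of side $N^{-s}$. Call a square {\it heavy} if its $\nu'$-mass exceeds $LN^{-d}$. There are at most $N^d/L$ heavy squares. A disc of radius $N^{-s}$ in $\mathcal B$ meets $O(1)$ of the $T$-translates of the squares, so it suffices to show that the heavy squares have total mass $o(1)$. Suppose instead that along a sequence of values of $N$ they have mass $\gtrsim1$. By (G1) there is then a set $A\subset\mathcal B$ of lifts of good points, with $\tilde\nu(A)\gtrsim1$, each of which has $\gtrsim M$ moves ending in heavy squares.

Let $\mathcal T$ be the set of preimages of heavy squares under the maps $T^{m'}gT^m$ which realise these moves. We first bound $|\mathcal T|$ from above. A heavy square contains a good point. By (\ref{scaled}), the coordinate $X$ of the preimage varies by $O(N^{1-s})=O(1)$ over the square. If $C_0$ is large enough, (G3) therefore leaves $O(M)$ possibilities for $(g,m')$, and there are $O(L)$ possibilities for $m$. Hence
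\begin{equation}\label{upper}
|\mathcal T|\lesssim MN^d.
\end{equation}

By (\ref{scaled}), each member of $\mathcal T$ is a parallelogram of length $O(N^{1-s})$ and width $O(N^{-1-s})$, with slope $-\theta$. For a move from $(X,Y)\in A$ this slope is $(Y+K\sigma)/X+O(1/N)$. So the slopes of the moves from a given point are $\delta$-separated. By (G2) and Lemma \ref{letters}(iv), an interval of length $t\in[\delta,1]$ contains at most
$$N^{o(1)}\max\{t,1/K\}M\leq N^{o(1)}t^\omega M$$
of them.

Cut $\mathcal B$ into squares $\Sigma$ of side $N^{1-s}$. Each parallelogram meets $O(1)$ of these, and lies in $O(1)$ $\delta$-tubes when $\Sigma$ is magnified to unit size. Let $\mu_\Sigma$ be the magnified copy of $N^{\ell(s-1)-o(1)}\tilde\nu|_{A\cap\Sigma}$. By hypothesis we can choose the $o(1)$ so that $\mu_\Sigma$ has mass at most $1$, and gives mass at most $t^\alpha$ to discs of radius $t\geq\delta$. The total mass of all the $\mu_\Sigma$ is $N^{\ell(s-1)-o(1)}$.

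An individual $\mu_\Sigma$ may be too light for Theorem \ref{RW}, so we superpose them. Take a very large number $Z$ of copies of each, and group the copies into at least $ZN^{\ell(s-1)-o(1)}$ disjoint packets of mass between $1$ and $2$. Translate the members of a packet, along with their tubes, by independent uniform vectors in $[0,1]^2$. The mass of a dyadic square of side $t\geq\delta$ is then a sum of independent variables of size $O(t^\alpha)$, with total expectation $O(t^2)$. By Chernoff's inequality, some choice of translations makes this mass $O(t^\alpha\log N)$ for all such squares at once. Select $\delta$-squares of comparable mass which together have mass $\gtrsim1/\log N$. They satisfy the hypotheses of Theorem \ref{RW} with $M_1\asymp M$, and with $N^{o(1)}$ in place of $\delta^{-\eta}$. Summing the conclusion over the packets and dividing by $Z$ gives
$$|\mathcal T|\geq MN^{\ell(s-1)+\min\{2\alpha,\alpha+\omega,2\}-o(1)}=MN^{\ell(s)+\min\{\alpha,\omega,2-\alpha\}-o(1)}.$$
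This contradicts (\ref{upper}).
\end{proof}

Say that a measure on $B$ {\it has profile} $P$ if, after discarding mass $o(1)$, its lift gives mass at most $N^{-P(s)+o(1)}$ to discs of radius $N^{-s}$, uniformly for $s\geq0$. Our functions $P$ will be non-decreasing, Lipschitz and eventually constant. It is therefore enough to check each fixed $s$ separately, with an arbitrarily small loss in the exponent.

For $0<\beta\leq\omega/2$ and $W\geq2$, let $P_{\beta,W}$ be the concave $C^1$ function on $\RR$ which equals $(2-\beta)s$ for $s\leq W$, then has second derivative $-\omega$ until its slope is zero, and is constant afterwards. We call these functions {\it standard}.

\begin{lemma}\label{wave}
{\rm(a)} For every small $F\subset B$ there is a standard $P$ such that $\nu(F)=o(1)$ whenever $\nu$ has profile $P$.

{\rm(b)} There is a standard $P_0$ with the following properties. A measure with profile $P_0$ gives mass $o(1)$ to the bad points. If a measure $\nu$ on the good points has profile $P_0$, then so does $\nu'$, and the mass lost in the step is $o(1)$. If $\nu$ also has profile $P_{\beta,W}(s-b)$ with $b\geq0$, then $\nu'$ has profile $P_{\beta,W}(s-b')$, where $b'=\max\{0,b-\beta/2\}$.
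\end{lemma}

\begin{proof}
(a) The preimage of $F$ in $\mathcal B$ has area $O(N^{-\eta})$, and its boundary lies on $N^{O(1)}$ lines. For $W$ large it is thus covered by $O(N^{2W-\eta})$ discs of radius $N^{-W}$. Take $\beta<\eta/W$.

(b) Choose $P_0$ by (a), for the union of the bad set with the small set which Lemma \ref{pull} attaches to it when $\rho_1=\rho_2=\rho$. This gives the assertions about mass.

Let $P(s)=P_{\beta,W}(s-b)$ be a profile of $\nu$, and let $s\geq1$. Apply Lemma \ref{step} to the chord $\ell$ of $P$ over $[s-1,s+1]$, which lies below $P$ there. The resulting exponent $\ell(s)+\min\{\alpha,\omega,2-\alpha\}$ is
$$\begin{array}{ll}
P(s+1)&\textrm{if }\alpha\leq\omega,\\
P(s-1)+2\geq P(s)+\beta&\textrm{if }\alpha\geq2-\omega,\\
\ell(s)+\omega\geq P(s)+\omega/2&\textrm{otherwise.}
\end{array}$$
In each case it is at least $P(s+\beta/2)$. If $\alpha=0$, the same bound follows from the bound at the point where $P$ becomes constant.

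For $P=P_0$ and $s=1$ the exponent is $P_0(0)+2=2$. Covering larger discs by discs of radius $1/N$, we get the exponent $2s$ for all $0\leq s\leq1$. This is at least $P_{\beta,W}(s-b')$ for every $b'\geq0$, which completes the proof.
\end{proof}

\section*{Starting the walk}

The walk has to begin with profile $P_0$. We obtain this by letting $c$ grow by a fixed power of $N$. Fix once and for all an element $u\in G$ with $h\neq0$ and $\sigma\neq\sigma'$. A letter for one large value of $N$ will do.

\begin{lemma}\label{start}
There is an $S>1$ with the following property. If $|c(a_z)|\asymp N^{1-S}$ and $p(a_z)=O(1)$, there is a random element $g_0\in G$ of norm $N^{O(1)}$ such that $g_0a_z$ lies in $B$, its law has profile $P_0$, and $\|g_0z-z\|\lesssim|D|$.
\end{lemma}

\begin{proof}
In this proof $h,\sigma,\sigma'$ are the constants attached to $u$. Let $l$ be a large integer and $S=2l$. Apply $l$ elements of the form $uT^m$ in turn, and let $c_0,c_1,\dots,c_l$ be the successive values of $c$. By (\ref{move}), we may choose $c_1$ freely in an arithmetic progression of difference $|hc_0|$, and
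$$c_{j+1}=h(\sigma-\sigma')+t_jc_j-c_{j-1}\qquad(1\leq j<l),$$
where $t_j$ may be chosen freely in a coset of $h\ZZ$. Put $\rho_j=(2|h|)^{j-l}\rho$. Choose $c_1$ uniformly among its possible values in $[\rho_1,2\rho_1)$. For $j\geq1$ let $c_{j+1}$ be the least possible value in $[\rho_{j+1},2\rho_{j+1})$. Then $|t_j|\asymp1/\rho$. A final power of $T$ brings the point into $B$. The bound on $g_0z-z$ follows from (\ref{drift}).

Suppose that $(c_{l-1},c_l)$ lies in a given square of side $\rho^l$, and work backwards. If $c_j$ and $c_{j+1}$ are known to within $O(\rho^{j+1})$, where $j\geq1$, then the recurrence leaves $O(1)$ possibilities for $t_j$. Each of them determines $c_{j-1}$ to within $O(\rho^j)$. So there are $O(1)$ possible sequences $(t_j)$. For each sequence, $c_l$ is an affine function of $c_1$ with slope of size $\asymp\rho^{1-l}$. Hence $c_1$ lies in one of $O(1)$ intervals of length $O(\rho^{2l-1})$. As $|c_0|\lesssim\rho^{2l-1}$, this has probability $O(\rho^{2l-2})$.

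Before the final power of $T$, our point therefore lies in any square of side $\rho^l$ in the $(c,p)$-plane with probability at most $O(\rho^{-2})$ times the area of the square. It is confined to the region $|p+\sigma'|\lesssim\rho$ of the strip, which meets each $T$-orbit $O(1)$ times. The powers of $T$ which carry this region to $\mathcal B$ have exponent $O(1/\rho)$, and take such a square to a set of diameter $O(\rho^{l-2})$ in the coordinates $X,Y$. So the lift of the law gives mass $O(t^2)$ to discs of radius $t\geq\rho^{l-2}$. Since $P_0(s)\leq2s$ for $s\geq 0$, and $P_0$ is eventually constant, this suffices when $l$ is large.
\end{proof}

\section*{Resonant points}

Different paths of the walk may end close together if it starts very near a rational point of small denominator. We use the stabiliser of that point to move away from it, much as Furstenberg does in \cite{Fur}. In this section distances in $\Aff$ are measured in the coordinates $c,p$.

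Let $C_1\geq S$ be a constant, and put $C_2=10C_1$. Call $a\in\Aff$ {\it resonant} if there are two non-commuting elements of $G$, of norm at most $N^{C_1}$, each of which moves $a$ by at most $N^{-6C_2}$.

\begin{lemma}\label{resonant}
Let $N$ be large. If $a_z$ is not a rational point of denominator at most $N^{C_2}$, there is a $g\in G$ such that $ga_z$ is not resonant and $|gz-z|\leq N^{-2C_2}|D|$.
\end{lemma}

\begin{proof}
Suppose that $a$ is resonant because of $\gamma_1,\gamma_2$. Their commutator $\gamma$ is a non-trivial element of $[G,G]$, so it is not conjugate to a power of a generator. Hence its linear part is hyperbolic, and $2-{\rm tr}\,\gamma$ is a non-zero integer, the trace being taken on $U/\RR r$. We have $|\gamma|\lesssim N^{4C_1}$. It follows that $\gamma$ has a unique fixed point $a_1\in\Aff$, that $a_1$ is rational of denominator at most $N^{C_2}$, and that
$$|a-a_1|\lesssim N^{8C_1-6C_2}.$$
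Distinct points of denominator at most $N^{C_2}$ are $\gtrsim N^{-2C_2}$ apart. Each $\gamma_i$ moves $a_1$ by at most $N^{-5C_2}$, and so fixes it. In particular, every resonant point lies within $N^{-5C_2}$ of a point of denominator at most $N^{C_2}$.

If $a_z$ is not resonant, take $g=1$. Otherwise apply the above to $a=a_z$. By hypothesis $a\neq a_1$, so after replacing $\gamma$ by its inverse if necessary, the points $\gamma^ka$, $k\geq0$, are unbounded. Each application of $\gamma$ multiplies the distance to $a_1$ by at most $N^{C_2}$. So for some $k$ this distance lies between $N^{-4C_2}$ and $N^{-3C_2}$, and then $\gamma^ka$ is not resonant.

Write $z=z_1+w$ with $w\in U$ and $a_{z_1}=a_1$. The vector $\gamma_iz_1-z_1$ lies in $U$ and is orthogonal to $U$, so it is a multiple of $r$. As $G$ fixes $r$, the commutator $\gamma$ fixes $z_1$. Hence $\gamma^kz-z=\gamma^kw-w$ lies in the plane $(\gamma-1)U$. Modulo $r$ it has length $O(N^{-3C_2}|D|)$. The projection from $(\gamma-1)U$ to $U/\RR r$ is invertible, with inverse of norm $O(|\gamma|^2)$. So $g=\gamma^k$ has the required property.
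\end{proof}

\section*{Proof of Proposition \ref{plane}}

Take $S$ from Lemma \ref{start}, and let $S'$ be given. We choose the remaining constants in the following order.

First fix $j$ with $2\rho K^{-j}\leq N^{-S'}$ for large $N$. Apply Lemma \ref{pull} $j$ times, starting from the empty subset of $B(\rho K^{-j})$. This gives a small set $F\subset B$ such that every point outside $F$ can reach $B(\rho K^{-j})$ in $j$ moves. Let $P=P_{\beta,W}$ be given by Lemma \ref{wave}(a) for $F$. Fix an integer $R$ with $\kappa R\geq1+\max P$.

Lemma \ref{start} followed by $R$ steps of the walk produces an element
\begin{equation}\label{word}
g=T^{m_R}g_R\cdots T^{m_1}g_1T^{m_0}g_0,\qquad g_1,\dots,g_R\in\X,
\end{equation}
of norm $N^{O(1)}$. Choose $C_1\geq S$ so that $g^{-1}$ and $g^{-1}\tilde g$ have norm at most $N^{C_1}$ for all such elements $g,\tilde g$. Put $C_2=10C_1$ and $q_0=N^{C_2}$.

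Suppose that the proposition fails for a sequence $N\to\infty$ and vectors $z$ depending on $N$. Applying a suitable $uT^m$, we can make $c(a_z)\asymp N^{1-S}$ and $p(a_z)=O(1)$. Then Lemma \ref{resonant} lets us make $a=a_z$ non-resonant as well. These operations preserve denominators, and change $z$ by $O(|D|)$ modulo $v$. Now apply Lemma \ref{start} and run the walk. By Lemma \ref{wave}(b), after any fixed number of steps it is alive with probability $1-o(1)$, and its law has profile $P_0$.

Put $b=6C_2+C_1+1$. We claim that after $R$ steps, any disc of radius $N^{-b}$ in $B$ has probability at most $N^{1-\kappa R}$. Condition on $g_0$. A path is then determined by its sequence of letters, and has probability at most $(8/M)^R\leq N^{-\kappa R}$. So we must show that at most $N$ sequences of letters lead to the disc.

If $ga$ and $\tilde ga$ both lie in the disc, then $g^{-1}\tilde g$ moves $a$ by at most $N^{-6C_2}$. Since $a$ is not resonant, all these quotients commute. As $G$ is free, the words $gg_0^{-1}$ lie in a single coset of a cyclic subgroup $\langle\gamma\rangle$.

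A letter in (\ref{word}) is applied at a point with $p=-\sigma+O(\rho)$, and produces a point with $p=-\sigma'+O(\rho)$. By Lemma \ref{letters}(iv) and (v), the exponents $m_1,\dots,m_{R-1}$ are therefore non-zero. So the letters can be read off from the reduced word $gg_0^{-1}$, as its maximal subwords not involving $T_0$. There are now two cases.
\begin{itemize}
\item If $\gamma$ is conjugate to a power of $T_i$, the coset consists of words $w_1T_i^mw_2$ with $w_1,w_2$ fixed, and we can choose $w_1,w_2$ so that $T_i^m$ is a syllable whenever $m\neq0$. Only one letter can then vary, and there are at most $|\X|+1$ sequences.
\item Otherwise $\gamma^m$ has at least $2|m|$ syllables. Our words have $O(\log N)$ syllables, so there are $O(\log N)$ of them.
\end{itemize}
This proves the claim.

Since $P(s-b)\leq0$ for $s\leq b$, the claim shows that the law after $R$ steps has profile $P(s-b)$. By Lemma \ref{wave}(b), after $\lceil2b/\beta\rceil$ further steps it has profile $P$. So with probability $1-o(1)$ the walk is then alive and outside $F$, and $j$ more moves bring it to a point with $0<c\leq N^{-S'}$. We have made $O(1)$ moves in all. By (\ref{drift}), each changes $z$ by $O(N^{1/10}|D|)$ modulo $v$. The conclusion of the proposition therefore holds for large $N$, contrary to assumption. \qed

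\section*{Descent in $\Sp(2n)$}

We now prove Theorem \ref{main}. Choose $0\neq v\in V_\ZZ$ such that $T_v\in\Gamma$ is a power of the given transvection. The orbit $\Delta=\Gamma v$ is Zariski dense in $V$. For $\ip vz\neq0$ put
$$\Lambda(z)=\|z\|/|\ip vz|.$$
Whenever we write $\Lambda(z)$, it is understood that $\ip vz\neq0$. Let $E=v^\perp/\RR v$, and fix a linear map $\pr:V\to E$ extending the quotient map on $v^\perp$. Then $\|z\|=|\pr\,z|+O(|\ip vz|)$.

Call a pair $x,y\in\Delta$ {\it admissible} if $v,x,y$ are linearly independent and pairwise non-orthogonal. The radical of their span is spanned by
$$r(x,y)=\ip xy v+\ip yv x+\ip vx y.$$
Admissible pairs are Zariski dense in $V\times V$, so the vectors $r(x,y)$ have Zariski dense image in $E$.

Proposition \ref{plane} makes $\Lambda$ large. The next lemma lets us spend some of this gain on changing $\pr\,z$.

\begin{lemma}\label{triangle}
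There is a dense subsemigroup $\Pi\subset\Sp(E)$ with the following property. For $\pi\in\Pi$ and $z\in V$ with $\ip vz\neq0$, there is a $\gamma\in\Gamma$ with
$$0<|\ip v{\gamma z}|\lesssim|\ip vz|,\qquad \pr\,\gamma z=\pi(\pr\,z)+O(|\ip vz|),$$
where the constants depend only on $\pi$.
\end{lemma}

\begin{proof}
Let $x,y$ be admissible, $r=r(x,y)$ and $\epsilon=|\ip vz|$. By (\ref{round}) we can apply powers of $T_v$, $T_x$ and $T_y$ in turn, so that the pairings with $x$, $y$ and $v$ become in turn non-zero and $O(\epsilon)$. Call the resulting vectors $z_1$, $z_2=z_1+tx$ and $z_3=z_2+t'y$. Up to errors $O(\epsilon)$ we have
$$\ip rz=\ip vx\ip y{z_1},\qquad t=\frac{\ip y{z_1}}{\ip xy},\qquad t'=t\,\frac{\ip vx}{\ip yv}.$$
So the assertion holds for the transvection
$$\pi(\zeta)=\zeta+\frac{\ip r\zeta}{\ip vx\ip xy\ip yv}\,r$$
of $E$. It then holds for the semigroup $\Pi$ generated by these transvections.

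Replacing $y$ by $T_v^ky$ does not change $\ip yv$, or $r$ modulo $v$, while $\ip xy$ takes arbitrarily large values of both signs. So the closure of $\Pi$ contains the whole one-parameter group of transvections along $r$. The elements $r\otimes r$ span ${\rm Sym}^2E=\mathfrak{sp}(E)$, by Zariski density, so these groups generate $\Sp(E)$.
\end{proof}

Since $E\neq0$, every unit vector of $E$ is shortened threefold by some element of $\Pi$, and lengthened threefold by another. By compactness of the unit sphere we get a constant $C_3$ with the following property.
\begin{itemize}
\item[$(*)$] If $\Lambda(z)\geq C_3$, there is a $\gamma\in\Gamma$ with $0<|\ip v{\gamma z}|\leq C_3|\ip vz|$ and with $\|\gamma z\|/\|z\|$ in whichever we choose of the intervals $[1/C_3,1/2]$ and $[2,C_3]$.
\end{itemize}

\begin{proposition}\label{descent}
There are constants $\Lambda_0,C>2$ such that for every $\Lambda_1\geq\Lambda_0$ there is a finite union $\mathcal E$ of $\Gamma$-orbits of rational lines with the following property. If $\Lambda(z)\geq\Lambda_1$ and $\RR z\notin\mathcal E$, there is a $\gamma\in\Gamma$ with $\Lambda(\gamma z)\geq\Lambda_1^2$ and with $\|\gamma z\|/\|z\|$ in whichever we choose of $[1/C,1/2]$ and $[2,C]$.
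\end{proposition}

\begin{proof}
For a unit vector $\zeta\in E$, the admissible pairs with $\ip{r(x,y)}\zeta\neq0$ are Zariski dense, so finitely many of the corresponding spaces $U={\rm span}(v,x,y)$ together span $V$. By compactness there is one finite family of admissible pairs with the following property: whenever $\Lambda(z)$ is large, the spaces $U$ of the family for which $|D|\gtrsim\|z\|$ together span $V$. Call these spaces {\it useful} for $z$.

Proposition \ref{plane} applies to each member of the family, after replacing $v,x,y$ by fixed multiples. Let $S$ serve for all of them. Put $N=\Lambda_1^{1/(S+1)}$, let $S'$ be a constant to be chosen below, and let $q_0$ serve for all members. If $\Lambda_0$ is large, then $|\ip vz|$ is small enough for that proposition in every useful space.

Suppose that $a_z$ has denominator at most $q_0$ in every useful space $U$. Then $\Lambda(z)\lesssim q_0$, and $\ip wz/\ip vz$ is a rational number of denominator at most $q_0$ for all $w\in U\cap V_\ZZ$. So $z/\ip vz$ lies in a lattice in $V_\ZZ\otimes\QQ$ which depends only on $q_0$, at bounded distance from $\RR v$. Since $T_v$ translates this vector by $v$, there are finitely many possibilities modulo $T_v$. Let $\mathcal E$ consist of the orbits of the corresponding lines.

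If $\RR z\notin\mathcal E$, Proposition \ref{plane} applies in some useful space. As $D$ is unchanged, it gives $z'\in\Gamma z$ with
$$\|z\|\lesssim\|z'\|\lesssim N\|z\|,\qquad0<|\ip v{z'}|\lesssim N^{-S'}\|z\|.$$
Now $O(\log N)$ applications of $(*)$ bring the ratio of norms into the desired interval, with $C=2C_3$. They multiply the pairing with $v$ by at most $N^{C_4}$, where $C_4$ does not depend on $S'$. Take $S'=2(S+1)+C_4+1$. For $\Lambda_0$ large, the value of $\Lambda$ then stays above $N^{2(S+1)}=\Lambda_1^2$ throughout, which also justifies each use of $(*)$.
\end{proof}

Define
\begin{equation}\label{omega}
\Omega=\Gamma\cdot\{z\in V:\ 0<|\ip vz|<\|z\|/\Lambda_0\}.
\end{equation}
This is a non-empty invariant open cone.

To prove (a), let $z$ be primitive with $\Lambda(z)>\Lambda_0$. Apply Proposition \ref{descent} repeatedly with $\Lambda_1=\Lambda_0$, at least halving $\|z\|$ each time. The function $\|\cdot\|$ is bounded below on $V_\ZZ\setminus\RR v$, so we must reach a line in $\mathcal E$. A rational line contains only two primitive vectors, and (a) follows.

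To prove (b), let $z$ be irrational with $\Lambda(z)>\Lambda_0$. Its orbit never meets a rational line. Apply Proposition \ref{descent} with $\Lambda_1=\Lambda_0,\Lambda_0^2,\Lambda_0^4,\dots$, choosing the interval each time so that the norm stays between $\|z\|/C$ and $C\|z\|$. Passing to a subsequence, we get $z_j\in\Gamma z$ with
$$0\neq\ip v{z_j}\to0,\qquad\pr\,z_j\to\zeta\neq0.$$
By Lemma \ref{triangle} there is also such a sequence with $\pi\zeta$ in place of $\zeta$, for each $\pi\in\Pi$. The powers of $T_v$ translate its terms along $v$ in steps which tend to zero. As $\Pi\zeta$ is dense in $E$, the closure of $\Gamma z$ contains $v^\perp$. It therefore contains the closure $\mathcal Z$ of $\bigcup_{x\in\Delta}x^\perp$.

On the other hand $\ip v{z_j}=\ip{x_j}z$ for certain non-zero lattice vectors $x_j\in\Delta$. So the distance from $z$ to $x_j^\perp$ tends to zero, and $z\in\mathcal Z$. Irrational vectors are dense in $\Omega$, whence
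$$\overline\Omega\subset\mathcal Z\subset\overline{\Gamma z}\subset\overline\Omega.$$
This completes the proof of Theorem \ref{main}. \qed

\section*{The seven thin cases}

To prove Theorem \ref{seven} it remains to show that the cone (\ref{omega}) has full measure. We use the following result of Filip (\cite{Filip}, Theorems 2 and 6). In each of the seven cases, view the orbifold fundamental group of the base as a Fuchsian group of finite covolume, acting on $V=\RR^4$ through $\Gamma$. Then the ratio of the first two singular values of $g$ tends to infinity as $g$ leaves finite subsets of the Fuchsian group. Moreover there is a continuous equivariant map $\xi:S^1\to\PP(V)$ such that $\xi(q)$ and $\xi(q')$ are not orthogonal when $q\neq q'$. By irreducibility, the image of $\xi$ spans $V$.

First, every $z\in V$ is orthogonal to some $\xi(q)$. The transvection $T_v$ is the image of a parabolic element $t$ with fixed point $q_*$, and $\xi(q_*)=[v]$ by continuity. So we may assume that $\ip vz\neq0$. On the connected set $S^1\setminus\{q_*\}$, represent $\xi(q)$ by the vector $\hat\xi(q)$ with $\ip v{\hat\xi(q)}=1$. Then $\hat\xi(t^mq)=\hat\xi(q)+mv$. Hence $\ip{\hat\xi(q)}z$ takes both signs, and vanishes somewhere.

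There are countably many cusps. So almost every $z$ is non-zero and orthogonal to $\xi(q)$ for some conical limit point $q$. We show that such a $z$ is not a point of density of $V\setminus\Omega$. Lebesgue's theorem then finishes the proof.

As $q$ is conical, there are group elements $g_j$ and points $q_1\neq q_2$ such that $g_jq\to q_1$, and $g_jq'\to q_2$ for all $q'\neq q$. After passing to a subsequence, $g_j/|g_j|$ converges to a map $w\mapsto\phi(w)y$ of rank one. By equivariance $[y]=\xi(q_2)$. We may also assume that $g_jz/|g_jz|$ converges to a vector $z_\infty$. This vector is orthogonal to $\xi(q_1)$, so it is not proportional to $y$. It follows that $\phi(z)=0$, that is, $\epsilon_j=|g_jz|/|g_j|\to0$. Uniformly for bounded $w$, we have
$$\frac{g_j(z+\epsilon_jw)}{|g_jz|}\longrightarrow z_\infty+\phi(w)y.$$

Choose $x\in\Delta$ with $\ip xy\neq0$ and $x\notin{\rm span}(y,z_\infty)$. The line $z_\infty+\RR y$ crosses $x^\perp$ transversally at a point outside $\RR x$. By (\ref{omega}), the nearby points of this line lie in $\Omega$. Since $\Omega$ is an invariant open cone, there is a fixed ball of vectors $w$ such that $z+\epsilon_jw\in\Omega$ for all large $j$. So $z$ is not a point of density of $V\setminus\Omega$. \qed

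\section{Why the algorithm has this shape}

A letter with $|h|\asymp H$ multiplies $c$ by about $H$ at a typical point, but by only a bounded factor on a proportion $1/H$ of the points. A lossless step should therefore be available as soon as $\sum1/|h|$ is large. The powers of one transvection already make this sum diverge, like the harmonic series, and this is why no largeness assumption on $\Gamma$ is needed. The situation resembles that of two Cantor sets whose dimensions add up to more than $1$ (\cite{MY}).

The sum also diverges for thin subgroups of ${\rm SL}(2,\ZZ)$ with a cusp, where the theorem fails. There the events attached to different letters all cluster near the limit set. The third transvection supplies the term $\sigma$ in (\ref{move}), which makes them pairwise almost independent when $c$ is small. This is the reason for working close to the hyperplane $v^\perp$.

Independence says nothing about a given point. Lemma \ref{start} turns a given point into a random one, but at a cost of $N^S$, far more than one move can repay. The role of Lemma \ref{wave} is that this cost is paid only once. The walk then continues for as many steps as we please without increasing $c$, and away from rational points of small denominator it gains entropy at every step. After enough steps it is sufficiently spread out to pay for a gain $N^{S'}$ with $S'$ as large as we like.

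\end{document}
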